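\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Unlikely intersections without non-degeneracy]{Unlikely intersections in abelian schemes without a non-degeneracy hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

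\begin{document}

\begin{abstract}
Let $\cA$ be an abelian scheme of relative dimension $g$ over a base of any dimension and let $X$ be a generating subvariety of dimension $d<g$, both defined over $\Qbar$. We prove that the points of $X$ lying in flat subgroup schemes of relative dimension at most $(g-d)/2$ are not Zariski dense. No non-degeneracy or variation hypothesis is needed. A refinement contains the theorem of Barroero and Capuano on curves. We also obtain a version over $\C$ which is uniform in $X$.
\end{abstract}

\maketitle

\section{Introduction}

Masser and Zannier \cite{MZ} proved that the points with abscissas $2$ and $3$ on the Legendre curve $E_\lambda$ are simultaneously torsion for only finitely many $\lambda$. Barroero and Capuano replaced torsion conditions by linear relations. Their Theorem 1.1 in \cite{BC} concerns a curve in an abelian scheme over a curve, all defined over $\Qbar$. If the curve lies in no proper subgroup scheme, even after a finite base change, then only finitely many of its points lie in flat subgroup schemes of codimension at least $2$. Here we allow the subvariety and the base to have any dimension.

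Let $S$ be a smooth irreducible quasi-projective variety, let $\pi:\cA\to S$ be an abelian scheme of relative dimension $g$, and let $X\subseteq\cA$ be an irreducible subvariety of dimension $d\ge1$. Unless we say otherwise, they are defined over $\Qbar$. The generic point of $X$ is a point $P$ of a geometric fiber $A$ of $\pi$. We call $X$ \emph{generating} if $P$ lies in no proper algebraic subgroup of $A$. We write $X^{\{c\}}$ for the intersection of $X$ with the union of the flat subgroup schemes of codimension at least $c$.

Pink's Conjecture 6.1 in \cite{Pink} predicts that $X^{\{d+1\}}$ is not Zariski dense in a generating $X$. Beyond curves, we know of three general results. Gao and Habegger \cite{GH} proved that the set $X^{\{g\}}$ of torsion points is not dense if $d<g$. Barroero, Capuano, Ge and Tropeano \cite{BCGT}, using Ge's height bound \cite{Ge}, treated subgroup schemes of relative dimension less than $t$ under the hypothesis that $X$ is $t$-nondegenerate. Finally, the preprint \cite{OAI} proves the conjecture when $S$ is a point. (The introduction of \cite{ZPs} reports an announcement of the whole Zilber--Pink conjecture, with no published proof.)

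Our main result applies to every generating subvariety of every abelian scheme.

\begin{theorem}\label{main}
Let $X$ be generating. If $c>d$ and $2c\ge g+d$, then $X^{\{c\}}$ is not Zariski dense in $X$.
\end{theorem}

The range can be enlarged in terms of the geometry of $X$. For a quotient $A'$ of $A$, let $P'$ be the image of $P$ and let $\delta(A',P')$ be the least transcendence degree of a field of definition of $(A',P')$. Put
$$
g_0=\max_{\delta(A',P')=0}\dim A',\qquad
\mu=\max_{\delta(A',P')<d}\bigl(\dim A'-g_0-\delta(A',P')\bigr).
$$

\begin{theorem}\label{refined}
Let $X$ be generating. If $c>\min\{d+\mu,\ (g-g_0+d)/2\}$, then $X^{\{c\}}$ is not Zariski dense in $X$.
\end{theorem}

For a curve we have $\mu=0$, and we recover Theorem 1.1 of \cite{BC}. If $X$ is $t$-nondegenerate, then $\mu\le g-g_0-d-t$, and we recover the non-density statement of \cite{BCGT} for generating $X$. The next result is uniform in $X$.

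\begin{theorem}\label{uniform}
Let $\cA\to S$ be defined over $\C$, and fix an immersion of $\cA$ in a projective space. For every $e$ there is an $e'$ with the following property. If $X\subseteq \cA$ is a generating complex subvariety of degree at most $e$ and $2c>g+\dim X$, then $X^{\{c\}}$ lies in a hypersurface of degree at most $e'$ which does not contain $X$.
\end{theorem}

We do not obtain the conjectured range $c>d$ for all $X$. We do obtain it for the points whose height is not much larger than that of their fiber. Below, $\hat h$ is a fiberwise N\'eron--Tate height and $h_F$ is the stable Faltings height.

\begin{theorem}\label{balanced}
Let $\cA=\cB_1\times_S\dots\times_S\cB_r$, where the $\cB_i$ have geometrically simple generic fibers, and let $X$ be generating. For every $\kappa>0$, the points $x=(x_1,\dots,x_r)\in X^{\{d+1\}}(\Qbar)$ such that
$$
\hat h(x_i)\le\kappa\max\{1,h_F(\cB_{i,\pi(x)})\}\quad\text{for all } i
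$$
are not Zariski dense in $X$.
\end{theorem}

To prove these theorems we take a generic sequence in $X^{\{c\}}$ and split $A$ according to the rates of growth of the height along it. The part of bounded height is treated by point counting, following \cite{HP,BC,GH,BCGT}. For the other parts we rescale the relations and pass to a limiting real endomorphism. The separation of height scales, the limiting projector and the choice of a general rescaling in Section \ref{unb} appear for a fixed abelian variety in \cite{OAI}. Compactness arguments with real homomorphisms were used earlier in \cite{Hab,Ge}.

In a family the simple factors of $A$ have height scales of their own. Our main tool, Proposition \ref{vojta}, is an inequality of Vojta type which treats together two kinds of relations: those among points at the scale of their abelian variety, and those among points at any larger scales. Its proof follows the method of Vojta, Faltings, Bombieri and R\'emond \cite{Vojta,Fal,BG,Rem}, with a volume estimate as in \cite{DGH}. Relations which mix the two kinds are lost, and this explains the factor $2$ in Theorem \ref{main}; see Remark \ref{gap}. Uniformity comes from fibered powers, as in \cite{Stoll,DGH}. No result of \cite{BCGT} or \cite{OAI} is used in the proofs.

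\section{Reduction to a point over an ultrapower}\label{red}

In this section all fields and subfields are algebraically closed of characteristic $0$.

A \emph{pair} $(A,P)$ is an abelian variety with a point. It is \emph{generating} if $P$ lies in no proper algebraic subgroup. Quotients, products and isogenies of pairs have the obvious meaning, and we often keep the letter $P$ for the image of $P$ in a quotient. A pair is \emph{defined over} a subfield $k$ if it is isomorphic to the base change of a pair over $k$.

Extending the field creates no new homomorphisms, abelian subvarieties or division points. So being defined over $k$ is preserved by isogenies, products, quotients, and passage to an abelian subvariety containing the point. Up to isogeny, a pair gives a point of the universal abelian variety $\mathfrak A_g$ with principal polarization and level $3$ structure. The pair is defined over $k$ exactly when this point is. Hence a pair defined over two subfields is defined over their intersection. We write $\delta(A,P/k)$ for the transcendence degree of this point over $k$, and omit $k$ when it is $\Qbar$.

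Every pair has a largest quotient defined over $k$, up to isogeny. By Poincar\'e reducibility, the pair is isogenous to the product of this quotient and a pair with no non-zero quotient defined over $k$.

\begin{lemma}\label{gen}
Let $(A_i,P_i)$, $1\le i\le r$, be generating pairs defined over fields $L_i$ which are algebraically independent over $k$. Suppose that none has a non-zero quotient defined over $k$. Then their product is generating.
\end{lemma}

\begin{proof}
Otherwise $\sum\phi_i(P_i)=0$ for homomorphisms $\phi_i$ to a simple abelian variety $B$, with $\phi_1\ne0$, say. As $(A_1,P_1)$ is generating, some other $\phi_i$ is non-zero. Then $(B,\phi_1(P_1))$ is defined over $L_1$ and over the algebraic closure of $L_2\cdots L_r$. It is therefore defined over $k$, a contradiction.
\end{proof}

A \emph{model} of $(A,P)$ over $k$ consists of a smooth irreducible affine $k$-variety $Y$, an abelian scheme $\cA\to Y$ with a section $\sigma$, and a point $y$ of $Y$, generic over $k$, such that $(A,P)=(\cA_y,\sigma(y))$. We require that every endomorphism of $A$ extends to $\cA$. Taking a finite cover of an open subset of the locus of the moduli point, we find a model with $\dim Y=\delta(A,P/k)$. Its point $y$ has coordinates in every field containing $k$ over which the pair is defined.

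For $\psi\in\End(A)\otimes\R$ we write $\rk\psi$ for half its rank on real homology, that is, its complex rank on the Lie algebra after embedding a field of definition in $\C$. We define $\rk(\psi|_B)$ for an abelian subvariety $B$ in the same way.

Fix a non-principal ultrafilter on a countable set of indices $n$. The words ``almost all'', limits, and the symbols $O$ and $o$ refer to this ultrafilter. Let $\Omega$ be the corresponding ultrapower of $\Qbar$. A variety, morphism or line bundle over $\Omega$ is represented by a sequence of such objects over $\Qbar$. Irreducibility, smoothness, ampleness and intersection numbers pass to almost all $n$.

Let $(A,P)$ be a pair over $\Omega$, represented by $(A_n,P_n)$. The ring $\End(A)$ has finite rank, so it acts on almost all $A_n$, with the same ranks. We define $c(A,P)$ to be the largest $c$ such that, for almost all $n$,
$$
\phi_n(P_n)=0\quad\text{for some }\phi_n\in\End(A)\text{ with }\rk\phi_n=c.
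$$
The $\phi_n$ need not be bounded. The number $c(A,P)$ is invariant under isogeny. It is additive on products whose factors have pairwise no common isogeny factor. Taking images of the subgroups $\ker\phi_n$, we see that for every quotient $A'$ of $A$
\begin{equation}\label{quot}
\dim A'-c(A',P)\le\dim A-c(A,P).
\end{equation}

\begin{lemma}\label{seq}
If $X^{\{c\}}$ is Zariski dense in $X$, there is an $x\in X(\Omega)$, generic over $\Qbar$, with $c(\cA_{\pi(x)},x)\ge c$.
\end{lemma}

\begin{proof}
The generic fiber of a flat subgroup scheme of codimension $c'$ is killed by an endomorphism of rank $c'$. This endomorphism extends to $\cA$ because $S$ is smooth, and it kills the subgroup scheme by flatness. Since $\Qbar$ is countable, $X^{\{c\}}(\Qbar)$ contains a sequence which eventually leaves every proper closed subset of $X$. Let $x$ be its class.
\end{proof}

\begin{lemma}\label{const}
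Suppose that $c(A_*,P_*)=0$ and that $c(A_*\times A_i,(P_*,P_i))\ge c$ for $1\le i\le r$. Then $c(\prod A_i,(P_i))\ge rc-\dim A_*$.
\end{lemma}

\begin{proof}
For almost all $n$, the $r$ subgroups given by the second hypothesis project onto $A_*$, by the first. Their fibered product over $A_*$ thus has codimension at least $rc$ in $A_*\times\prod A_i$. Now apply \eqref{quot}.
\end{proof}

A \emph{scale} is a sequence $H$ of real numbers at least $1$. With $h$ the absolute logarithmic Weil height, put
$$
F(H)=\{z\in\Omega:h(z)=O(H)\},\qquad F^-(H)=\{z\in\Omega:h(z)=o(H)\},
$$
the latter for unbounded $H$ only. These are algebraically closed subfields of $\Omega$.

Suppose $A$ is embedded by a symmetric line bundle over $F(H)$. Then $|h-\hat h|=O(H)$ uniformly on $A_n(\Qbar)$, by the Silverman--Tate theorem \cite[Theorem A]{Sil}. Also $h_F(A_n)\le O(H)$, since the Faltings height is bounded linearly by a moduli height. We extend $\|\cdot\|=\hat h^{1/2}$ to $A_n(\Qbar)\otimes\R$. For a fixed norm on $\End(A)\otimes\R$ we have $\|\psi x\|\le\gamma|\psi|\,\|x\|$, with $\gamma$ independent of $n$, $\psi$ and $x$.

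\section{Betti coordinates and functional transcendence}

Let $(Y,\cA,\sigma)$ be a model over $\C$ of a generating pair $(A,P)$ of dimension $g$. Locally on $Y(\C)$, the coordinates of a logarithm of $\sigma$ in a basis of periods form a real analytic map $\beta$ to $\R^{2g}$. The algebra $\End(A)\otimes\R$ acts on $\R^{2g}$. For an abelian subvariety $B\subseteq A$ put
$$
e(B)=\dim Y-\delta(A/B,P/\C).
$$

\begin{proposition}\label{AS}
There are a dense open $Y'\subseteq Y$ and a finite set $\Sigma$ of abelian subvarieties of $A$ with the following property. Let $\psi\in\End(A)\otimes\R$ and $\epsilon\in\{0,1\}$. Suppose that $\psi\circ\beta$ maps a non-constant real analytic arc in $Y'(\C)$ into a real algebraic set of dimension at most $\epsilon$. Then some $B\in\Sigma$ satisfies
$$
e(B)\ge1\quad\text{and}\quad e(B)\ge\rk(\psi|_B)+1-\epsilon .
$$
If the model comes from $\Qbar$, then $Y'$ can be defined over $\Qbar$.
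\end{proposition}

We first recall two theorems of Gao. Let $\mathbf u:\C^g\times\mathfrak H_g\to\mathfrak A_g(\C)$ be the uniformization. The smallest weakly special subvariety $W^{ws}$ containing an irreducible $W\subseteq\mathfrak A_g$ is the image of an orbit $N(\R)^+\tilde y$. Here $(Q,\mathcal Y)$ is a connected mixed Shimura subdatum, $\tilde y\in\mathcal Y$, and $N$ is normal in $Q$. The unipotent radical of $N$ is a subspace of $\Q^{2g}$. Along the orbit it is the homology of an abelian subvariety $B_W$, and the fibers of the orbit over $\mathfrak H_g$ are cosets of $\Lie B_W$.

The \emph{defect} of $W$ is $\dim W^{ws}-\dim W$. We call $W$ \emph{weakly optimal} in a variety $V\supseteq W$ if every strictly larger irreducible subvariety of $V$ has larger defect. Theorems 3.5 and 8.2 of \cite{Gao} give the following.
\begin{itemize}
\item[(G1)] If $Z$ is an irreducible germ of a complex analytic curve in $\C^g\times\mathfrak H_g$ and $W$ is the Zariski closure of $\mathbf u(Z)$, then $\dim Z^{Zar}+\dim W\ge\dim W^{ws}+1$.
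\item[(G2)] For a fixed $V$, finitely many triples $(Q,\mathcal Y,N)$ suffice to describe $W^{ws}$ for all weakly optimal $W\subseteq V$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{AS}]
If $e(0)\ge1$ we take $B=0$. Otherwise, after an isogeny, a finite cover and shrinking, the moduli map $\iota:Y\to\mathfrak A_g$ is \'etale onto an open subset of an irreducible variety $V$.

By (G2), the $B_W$ with $W$ weakly optimal in $V$ have bounded degree. Let $\Sigma$ consist of the abelian subvarieties of $A$ satisfying the same bound. We choose $Y'$ so that:
\begin{enumerate}
\item $\iota(Y')$ avoids those special subvarieties $\mathbf u(\mathcal Y)$ in (G2) which do not contain $V$;
\item in the fibers over $Y'$, every abelian subvariety satisfying the degree bound is a specialization of a member of $\Sigma$;
\item for $B\in\Sigma$, the fibers in $Y'$ of the moduli map of $(A/B,P)$ have dimension $e(B)$.
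\end{enumerate}
We can achieve (2) because abelian subvarieties of bounded degree are parametrized by a finite $Y$-scheme. Special subvarieties are defined over $\Qbar$, which gives the last assertion of the proposition.

Lift a piece of the arc to $\C^g\times\mathfrak H_g$ and complexify it to a germ $Z$, which has the same Zariski closure. Let $W$ be as in (G1), and let $\Gamma$ be the complexification of the given real algebraic set. The lifted arc lies in the constructible subset of the orbit above $W^{ws}$ formed by the $(z,\tau)$ such that $\psi$ is complex linear at $\tau$ and $\psi z\in(1\ \tau)\Gamma$. The fibers of this set over $\mathfrak H_g$ have dimension at most $\dim B_W-\rk(\psi|_{B_W})+\epsilon$. So (G1) gives
\begin{equation}\label{W}
\dim W\ge\rk(\psi|_{B_W})+1-\epsilon .
\end{equation}

Enlarge $W$ to a weakly optimal $W'\subseteq V$ whose defect is not larger, and work on a branch of $W'$ containing the arc. Then $B_W\subseteq B_{W'}$ and
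$$
\dim W'-\dim W\ge\dim W'^{ws}-\dim W^{ws}\ge\dim B_{W'}-\dim B_W .
$$
Hence \eqref{W} holds for $W'$, and $\dim W'\ge1$.

Let $(Q,\mathcal Y,N)$ be the triple of $W'$. By (1), $\mathbf u(\mathcal Y)$ contains $V$. As $(A,P)$ is generating, the unipotent radical of $Q$ is all of $\Q^{2g}$. Since $N$ is normal, it acts trivially on the quotient of $\Q^{2g}$ by its own unipotent radical. Thus the quotient pair by $B_{W'}$ is constant along $W'$. By (2), $B_{W'}$ comes from some $B\in\Sigma$, and by (3) we have $e(B)\ge\dim W'$.
\end{proof}

\section{Points of bounded height}

We use two known results. The first is \cite[Proposition 6.1]{BC}. Consider a bounded number of points of bounded N\'eron--Tate height on an abelian variety whose dimension, polarization degree and Faltings height are bounded. If everything is defined over a number field of degree $D$, then the lattice of $\Z$-relations among the points has generators whose norm is bounded by a fixed polynomial in $D$.

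The second is \cite[Corollary 7.2]{HP}. Let $Z_\phi\subseteq\R^a\times\R^b$ be a family of sets definable in $\R_{\rm an}$, with parameter $\phi$, and let $\varepsilon>0$. There is a $\gamma$, independent of $\phi$ and of $T\ge1$, with the following property. Suppose that more than $\gamma T^\varepsilon$ points of $\R^b$ occur as second coordinates of points of $Z_\phi$ whose first coordinate is integral of norm at most $T$. Then $Z_\phi$ contains a definable continuous path with semialgebraic first coordinate and non-constant second coordinate.

\begin{proposition}\label{bounded}
If $(A,P)$ is generating and defined over $F(1)$, then $c(A,P)\le\delta(A,P)$.
\end{proposition}

\begin{proof}
We use induction on $\delta=\delta(A,P)$, and may assume $c=c(A,P)>0$. Take a model $(Y,\cA,\sigma,y)$ over $\Qbar$ of dimension $\delta$. After shrinking, $Y=Y'$ in Proposition \ref{AS}. The points $y_n$ representing $y$ have bounded height. Fix a number field $k_0$ over which $Y$, $\cA$, $\sigma$ and all endomorphisms are defined, and put $D_n=[k_0(y_n):k_0]$.

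Apply the first result to the images of $\sigma(y_n)$ under a $\Z$-basis of $\End(A)$. It shows that the annihilator of $\sigma(y_n)$ has generators $\alpha_i$ of norm polynomially bounded in $D_n$. Let $\dagger$ be a Rosati involution. A fixed multiple $\phi_n$ of $\sum\alpha_i^\dagger\alpha_i$ lies in $\End(A)$, kills $\sigma(y_n)$, has rank $c$, and satisfies $|\phi_n|=O(D_n^\kappa)$ for a constant $\kappa$.

If $D_n$ were bounded, almost all $\phi_n$ would be equal and would kill $P$. This is impossible, so $D_n\to\infty$. In particular $\delta>0$.

As the height is bounded, at least half of the conjugates of $y_n$ lie in a fixed compact subset of the affine variety $Y(\C)$. Cover this set by finitely many closed coordinate balls on which $\beta$ is analytic. One ball $\Delta$ contains a fixed positive proportion of the conjugates. At each of them, $\phi_n\circ\beta$ takes an integral value of norm $O(D_n^\kappa)$.

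Apply the second result to $Z_\phi=\{(\phi\beta(w),w):w\in\Delta\}$ with $\varepsilon<1/\kappa$. Definable paths are piecewise analytic, so for almost all $n$ we get an arc as in Proposition \ref{AS}, with $\psi=\phi_n$ and $\epsilon=1$. Since $\Sigma$ is finite, a single $B$ satisfies $e(B)\ge\max\{1,\rk(\phi_n|_B)\}$ for almost all $n$.

The image of $\ker\phi_n$ in $A/B$ has codimension $c-\rk(\phi_n|_B)$. By induction,
$$
c-e(B)\le c(A/B,P)\le\delta(A/B,P)=\delta-e(B).\qedhere
$$
\end{proof}

\section{A Vojta inequality}\label{voj}

The following setting is used in this section and the next. Let $H_1,\dots,H_m$, with $m\ge1$, be scales whose terms are powers of $4$, such that
$$
H_1\to\infty,\qquad H_j=o(H_{j+1}).
$$
Put $F_j=F(H_j)$ and $F_j^-=F^-(H_j)$. For each $j$, let $(A_j,P_j)$ be a non-zero generating pair defined over $F_j$ with no non-zero quotient defined over $F_j^-$. Put $d_j=\delta(A_j,P_j/F_j^-)\ge1$. In these two sections $d=\sum d_j$.

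After an isogeny we write
$$
A_j=C_j\times V_j,
$$
where $C_j$ is defined over $F_j^-$ and no simple factor of $V_j$ is. Put $(A,P)=\prod(A_j,P_j)$, $C=\prod C_j$ and
$$
E=\End(C)\times\End(V_1)\times\dots\times\End(V_m).
$$
This ring may be smaller than $\End(A)$, because $V_i$ and $C_j$ may have a common factor for $i<j$. For $\lambda\in\R^m$, let $[\lambda]\in E\otimes\R$ act on $A_j$ as $\lambda_j$. We call $\psi\in E\otimes\R$ \emph{null} if
$$
\bigl\|\psi\,[H_1^{-1/2},\dots,H_m^{-1/2}]\,P\bigr\|=o(1).
$$

Choose a model $(Y_j,\cA_j,\sigma_j,y_j)$ of $(A_j,P_j)$ over $F_j^-$, of dimension $d_j$, with $y_j\in Y_j(F_j)$. We may take $\cA_j=C_j\times\mathcal V_j$ and $\sigma_j=(\sigma_j',\sigma_j'')$. Let $(Y,\cA,\sigma)$ be the product of these families over $\Omega$, and put $y=(y_j)$. The ring $E$ acts on $\cA$. The field $\Omega$ is isomorphic to $\C$, and we fix an isomorphism in order to speak of the Betti coordinates $\beta$ of $\sigma$.

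\begin{proposition}\label{vojta}
If $\psi$ is null, then $\psi\circ\beta$ is nowhere an immersion.
\end{proposition}

We need Faltings' product theorem \cite{Fal}, in the form with height bounds given in \cite{Ev}.

\begin{theorem}\label{product}
Given $d_1,\dots,d_m$ and $\varepsilon>0$, there is a $\gamma$ with the following property. Let $\delta_1,\dots,\delta_m$ be integers with $\delta_j\ge\gamma\delta_{j+1}$ and $\delta_m\ge\gamma$. Let $R\ne0$ be a polynomial over $\Qbar$ of degree at most $\delta_j$ in the block $z_j$ of $d_j$ variables. Suppose that every monomial $\prod(z_j-\zeta_j)^{\tau_j}$ in its expansion at an algebraic point $\zeta$ satisfies $\sum|\tau_j|/\delta_j\ge\varepsilon$. Then some $\zeta_j$ is a zero of a non-zero polynomial of degree at most $\gamma$ and height at most $\gamma(h(R)+\delta_1)/\delta_j$.
\end{theorem}

The cited theorem gives a proper subvariety through $\zeta_j$, and its Chow form gives the polynomial. The case $m=1$ follows by adding a variable on which $R$ does not depend.

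\begin{proof}[Proof of Proposition \ref{vojta}]
Suppose that $\psi\circ\beta$ is an immersion on a closed ball $\Delta$. Put
$$
\Lambda=H_m^2,\qquad a_j=(\Lambda/H_j)^{1/2}.
$$
The $a_j$ are powers of $2$, with $a_j/a_{j+1}\to\infty$. We shall choose two integers $b$ and $q$, independent of $n$. The positive constants $\gamma_i$ do not depend on $b$, $q$ or $n$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on $b$ and $q$.

\smallskip
\emph{Step 1: a line bundle.}
We make the following choices over $F_j^-$. Let $w_j$ be affine coordinates on $Y_j$, and let $z_j:Y_j\to\mathbb A^{d_j}$ be a finite linear projection. Embed $C_j$ and the fibers of $\mathcal V_j$ by symmetric line bundles, the former in a projectively normal way. Embed $C$ by the Segre map.

The coordinates of $\zeta_j=z_j(y_j)$ are algebraically independent over $F_j^-$. In particular, the first coordinate of $\zeta_1$ satisfies $h(\zeta_{11})\ge H_1/\gamma_1$.

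Choose $\phi=(\phi_0,\phi_1,\dots,\phi_m)\in E$ with $|\phi-q\psi|\le\gamma_2$. As $\psi$ is null,
\begin{equation}\label{small}
\|\phi[a_1,\dots,a_m]P\|^2\le\gamma_3\Lambda .
\end{equation}
Let $f_j$ be a tuple of regular functions on $Y_j$, defined over $F_j^-$, which represents the Segre product of $(1:w_j)$, $\sigma_j'$ and $\phi_j\sigma_j''$. Let $\overline Y_j$ be the closure of its image, with hyperplane bundle $L_j$. The maps $\sigma'_j$ and $(1:w_j)$ extend to $\overline Y_j$. Let $M_j$ be the pull-back of $\mathcal O(1)$ under the second.

On $\overline Y=\prod\overline Y_j$ let $\Phi$ be the Segre product of
$$
\phi_0(a_1\sigma_1',\dots,a_m\sigma_m'),\quad f_1^{\otimes a_1^2},\ \dots,\ f_m^{\otimes a_m^2}.
$$
This is a closed immersion. In additive notation, it pulls $\mathcal O(1)$ back to
$$
\cM_a=\bigl(\phi_0(a_1\sigma_1',\dots,a_m\sigma_m')\bigr)^*\mathcal O(1)+\sum a_j^2L_j .
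$$
By \eqref{small} and the comparison between $h$ and $\hat h$,
\begin{equation}\label{hPhi}
h(\Phi(y))\le\gamma_4\Lambda .
\end{equation}
We now fix an integer $b>\gamma_1\gamma_4$.

\smallskip
\emph{Step 2: intersection numbers.}
Let $\cM$ be $\cM_a$ with all $a_j$ replaced by $1$, and put $M=\sum M_j$. These bundles are nef and defined over $\Omega\cong\C$.

The number $\cM^d$ is at least the degree of $\phi\sigma(Y)$ in a fixed projective immersion of $\cA$. This degree is a constant times the Fubini--Study volume. On the compact set $\cA|_\Delta$, the map to $\R^{2\dim A}/\Z^{2\dim A}$ given by Betti coordinates has bounded derivative. Since $\phi/q$ tends to $\psi$ as $q$ grows, and $\psi\circ\beta$ is an immersion on $\Delta$, we get
$$
\cM^d\ge q^{2d}/\gamma_5\quad\text{for large } q.
$$

On the other hand, $\cM\cdot M^{d-1}$ is a constant plus the Weil height of $\phi\sigma$ over the function field of $Y$, polarized by $M$. This height is a quadratic form up to a bounded function, so $\cM\cdot M^{d-1}\le\gamma_6q^2$. The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} then give $\cM^i\cdot M^{d-i}\le(\gamma_6q^2)^i$. We can therefore fix $q$ so large that $(\cM+bM_1)^d<\frac32\cM^d$.

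This inequality holds for almost all $n$, and from now on we work with such an $n$. Represent the class of $\mathcal O(1)$ on $C$ by an invariant form, and the classes of $L_j$ and $M_j$ by forms on $\overline Y_j$. The form of $\cM_a$ is then obtained from that of $\cM$ by multiplying tangent vectors to the $j$-th factor by $a_j$. The same operation takes $\cM+bM_1$ to $\cM_a+ba_1^2M_1$. It multiplies top exterior powers by $\prod a_j^{2d_j}$, so
\begin{equation}\label{vol}
(\cM_a+ba_1^2M_1)^d<\tfrac32\cM_a^d .
\end{equation}

\smallskip
\emph{Step 3: local estimates.}
Choose a number field containing the data for the index $n$. We write $\sum_v$ for the sum over its places with the weights of the absolute height, and $|\cdot|_v$ for the maximum norm. For sets $U_v\subseteq Y(\C_v)$ and a tuple $f$ of regular functions, put
$$
h_U(f)=\sum_v\log\sup_{U_v}|f|_v .
$$
If $\Psi$ is a fixed tuple of forms of degree $e$ over $F_j^-$, then
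\begin{equation}\label{up}
h_U(\Psi(f))\le e\,h_U(f)+o(H_j).
\end{equation}
If moreover $\Psi$ has no common zero on a fixed projective $F_j^-$-variety containing $f(y)$, the Nullstellensatz gives
\begin{equation}\label{low}
h(\Psi(f(y)))\ge e\,h(f(y))-o(H_j).
\end{equation}
The error terms do not depend on $f$ or $U$.

Represent $\sigma_j'$ by a tuple $p_j$ of regular functions over $F_j^-$. Duplication on $C_j$ is given by quartic forms without a common zero. Apply them $\log_2a_j$ times to $p_j$, and let $p$ be the Segre product of the resulting tuples.

The morphism $\phi_0$ is described by finitely many tuples $\Psi_i$ of forms of one degree over $F_m^-$. Each represents $\phi_0$ wherever it is non-zero, and together they have no common zero on $C$. Put
$$
\Phi_i=\Psi_i(p)\otimes f_1^{\otimes a_1^2}\otimes\dots\otimes f_m^{\otimes a_m^2},
$$
and let $\widetilde\Phi$ be the concatenation of the $\Phi_i$. Each $\Phi_i$ represents $\Phi$ wherever it is non-zero, and has degree $O(a_j^2)$ in $w_j$.

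We use two families of sets. The first is $T_v=\{|z|_v\le1\}$, where $z=(z_1,\dots,z_m)$. The entries of $p_j$ and $f_j$ are integral over $F_j^-[z_j]$, so $h_T(p_j)$ and $h_T(f_j)$ are at most $o(H_j)$. Iterating \eqref{up} and using $a_j^2H_j=\Lambda$, we get
\begin{equation}\label{T}
h_T(\widetilde\Phi)\le o(\Lambda).
\end{equation}

The second consists of polydiscs around $y$. The map $z_j$ is \'etale at the generic point $y_j$, so each entry $f$ of $w_j$, $p_j$ or $f_j$ has an expansion $\sum f_\tau(z_j-\zeta_j)^\tau$. Its minimal polynomial over $F_j^-(z_j)$ has non-zero derivative at $y_j$. Hence $f-f(y_j)$ solves an equation $Z=\Pi(z_j-\zeta_j,Z)$, where $\Pi$ is a polynomial over $F_j$ with $\Pi(0,0)=\partial_Z\Pi(0,0)=0$. The method of majorants, as in Eisenstein's theorem \cite[\S11.4]{BG}, gives
$$
|f_\tau|_v\le B_v^{|\tau|}\quad(\tau\ne0),\qquad B_v\ge1,\qquad \sum_v\log B_v=O(H_j).
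$$

Take $\rho_{j,v}=\min\{1,|p_j(y_j)|_v,|f_j(y_j)|_v\}/B_v$, divided by a suitable constant if $v$ is archimedean. Let $U_v$ be the lift through $y$ of the open polydisc with these radii. Then
\begin{equation}\label{radii}
\sum_v\log\rho_{j,v}^{-1}=O(H_j),
\end{equation}
and $h_U(f)-h(f(y))=O(1)$ for $f=p_j$ and $f=f_j$. By \eqref{up} and \eqref{low}, each duplication multiplies the bound for this difference by $4$ and adds $o(H_j)$. The difference is subadditive under Segre products. Applying \eqref{up} and \eqref{low} once more, to the concatenation of the $\Psi_i$, we obtain
\begin{equation}\label{osc}
\sum_v\omega_v=o(\Lambda),\qquad\text{where }\ \omega_v=\log\frac{\sup_{U_v}|\widetilde\Phi|_v}{|\widetilde\Phi(y)|_v}.
\end{equation}

\smallskip
\emph{Step 4: an auxiliary identity.}
Let $k$ be an integer, sufficiently large in terms of $n$. Choose $\ell$ monomials of degree $k$ in $\Phi$ which form a basis of $H^0(\overline Y,k\cM_a)$. Then $\ell\sim k^d\cM_a^d/d!$. We look for linear combinations $R_0,R_1$ of these monomials with
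\begin{equation}\label{aux}
R_0(\Phi)=z_{11}^{\,kba_1^2}\,R_1(\Phi).
\end{equation}
After homogenizing, this is an equation in $H^0(\overline Y,k(\cM_a+ba_1^2M_1))$. By \eqref{vol}, it imposes at most $3\ell/2$ conditions on $2\ell$ unknowns.

The points of $Y$ at which $\widetilde\Phi\ne0$ and all coordinates of $z$ are roots of unity are Zariski dense. So the conditions are given by evaluation at no more than $3\ell/2$ of them. By \eqref{T}, each resulting linear form has height $o(k\Lambda)$. The space of solutions thus has dimension at least $\ell/2$ and height at most $\frac32\ell\,(o(k\Lambda)+\log2\ell)$.

By the Bombieri--Vaaler form of Siegel's lemma \cite[\S2.9]{BG}, this space contains a non-zero vector whose height is at most the height of the space divided by its dimension, plus a constant depending on the number field. For large $k$ we therefore get a solution $R=(R_0,R_1)$ with
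\begin{equation}\label{hR}
h(R)+\log\ell=o(k\Lambda).
\end{equation}
Both sides of \eqref{aux} are non-zero, since the monomials are independent.

\smallskip
\emph{Step 5: the index is small.}
Let $\Phi^\circ$ be $\Phi$ divided by a coordinate which does not vanish at $y$. Among the exponents $\tau=(\tau_j)$ occurring in the expansion of $R_1(\Phi^\circ)$ at $y$, choose one of least weight $\sum|\tau_j|/a_j^2$. We claim that
\begin{equation}\label{index}
\sum|\tau_j|/a_j^2=o(k).
\end{equation}

Take $i$ with $\Phi_i(y)\ne0$, and let $R^*\in\Qbar[z]$ be the norm of $R_1(\Phi_i)$ under the finite map $z$, which has bounded degree. This non-zero polynomial is divisible by $R_1(\Phi_i)$ in the coordinate ring of $Y$. So no exponent of smaller weight than $\tau$ occurs in its expansion at $\zeta$.

The degree of $R^*$ in $z_j$ is at most $\delta_j=\gamma'ka_j^2$, with an integer $\gamma'$ independent of $n$. Its coefficients are bounded by its supremum on the unit polydisc, so \eqref{T} and \eqref{hR} give $h(R^*)=o(k\Lambda)$. Also $\delta_1=o(k\Lambda)$.

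If \eqref{index} failed, Theorem \ref{product} would give, for some $j$ and almost all $n$, a non-zero polynomial of bounded degree and height $o(k\Lambda)/\delta_j=o(H_j)$ vanishing at $\zeta_j$. After normalizing one coefficient to be $1$, this is an algebraic relation over $F_j^-$. No such relation exists, which proves the claim.

\smallskip
\emph{Step 6: conclusion.}
For $s=0,1$, let $\xi_s$ be the coefficient of $(z-\zeta)^\tau$ in $R_s(\Phi^\circ)$. As $\tau$ has least weight, multiplying $R_s(\Phi^\circ)$ by a power series multiplies this coefficient by the constant term of the series. In particular $\xi_0=\zeta_{11}^{kba_1^2}\xi_1$.

At a place $v$, choose $i$ such that $|\Phi_i(y)|_v$ is maximal. Then $\Phi_i$ is $\Phi^\circ$ times a unit at $y$. Cauchy's inequality for $R_s(\Phi_i)$ on $U_v$ gives
$$
\log|\xi_s|_v\le\log|R|_v+k\log|\Phi^\circ(y)|_v+k\omega_v+\sum_j|\tau_j|\log\rho_{j,v}^{-1},
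$$
with an additional term $\log\ell$ if $v$ is archimedean. Sum over $v$ and use \eqref{hPhi}, \eqref{radii}, \eqref{osc}, \eqref{hR} and \eqref{index}. We obtain
$$
kb\Lambda/\gamma_1\le kba_1^2\,h(\zeta_{11})=h(\xi_0:\xi_1)\le k\gamma_4\Lambda+o(k\Lambda).
$$
This contradicts the choice of $b$.
\end{proof}

\section{Points of unbounded height}\label{unb}

We keep the setting of Section \ref{voj}.

\begin{lemma}\label{graded}
If $\psi\circ\beta$ is nowhere an immersion, there are abelian subvarieties $B_j\subseteq A_j$ such that
$$
\sum_j\bigl(d_j-\delta(A_j/B_j,P_j/F_j^-)\bigr)>\rk\bigl(\psi|_{B_1\times\dots\times B_m}\bigr).
$$
\end{lemma}

\begin{proof}
Abelian subvarieties of $A_j$ correspond to abelian subschemes of $\cA_j$. The numbers $\delta$ are dimensions of images of $Y_j$ under moduli maps, so they are unchanged by extending the constants to $\Omega$. In this proof we may therefore replace $(A_j,P_j)$ by the generic pair over $K_j=\overline{\Omega(Y_j)}$. The fields $K_j$ are algebraically independent over $\Omega$. Their product pair $(A,P)$ has endomorphism ring $E$, and it is generating by Lemma \ref{gen}.

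There are countably many abelian subvarieties $B\subseteq A$. Choose $\lambda\in\R_{>0}^m$ at which $\rk(\psi[\lambda]|_B)$ is maximal for each of them. As $Y$ is a product, the differential of $\psi[\lambda]\circ\beta$ is that of $\psi\circ\beta$ composed with an invertible scaling. So $\psi[\lambda]\circ\beta$ is nowhere an immersion. By the constant rank theorem it is constant on a non-constant analytic arc in $Y'$. Proposition \ref{AS} with $\epsilon=0$ gives a $B$ with $e(B)>\rk(\psi[\lambda]|_B)$.

Let $B_j$ be the image in $A_j$ of the identity component of $B\cap(A_1\times\dots\times A_j)$. As $s\to\infty$, the space $[s,s^2,\dots,s^m]\Lie B$ tends to $\bigoplus\Lie B_j$. By semicontinuity and the choice of $\lambda$,
$$
\rk(\psi|_{B_1\times\dots\times B_m})\le\rk(\psi[\lambda]|_B)<e(B).
$$

Let $K_B$ be the smallest algebraically closed field containing $\Omega$ over which $(A/B,P)$ is defined. Up to isogeny, $A_j/B_j$ is a quotient of the image of $A$ in $A/B\times\prod_{i>j}A_i$. Hence $(A_j/B_j,P_j)$ is defined over the algebraic closure of $K_BK_{j+1}\cdots K_m$. Adjoining $K_j$ to this field raises the transcendence degree by at most $d_j-\delta(A_j/B_j,P_j/\Omega)$. These increments add up to $e(B)$, and the lemma follows.
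\end{proof}

\begin{lemma}\label{null}
Every null $\psi\in E\otimes\R$ satisfies $\rk\psi<d$.
\end{lemma}

\begin{proof}
We use induction on $d$. Suppose that $\rk\psi\ge d$. By Proposition \ref{vojta} we can apply Lemma \ref{graded}. Put $B=\prod B_j$, let $\varpi:A\to A/B$ be the projection, and put $d'=\sum\delta(A_j/B_j,P_j/F_j^-)<d$.

The map $\varpi$ respects the factors $C$ and $V_j$. By semisimplicity, there is a real endomorphism $\psi'$ of $A/B$ respecting these factors whose kernel on homology is $\varpi(\ker\psi)$. Then $\psi'\varpi$ factors through $\psi$. As $\varpi$ commutes with the scalings $[\lambda]$, it follows that $\psi'$ is null. Moreover
$$
\rk\psi'=\rk\psi-\rk(\psi|_B)>d'.
$$
In particular $A/B\ne0$. The non-zero pairs among the $(A_j/B_j,P_j)$ satisfy our hypotheses, so this contradicts the induction hypothesis.
\end{proof}

\begin{proposition}\label{unbounded}
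We have $c(C,P)+\sum_jc(V_j,P)<d$.
\end{proposition}

\begin{proof}
Let $c$ be the left-hand side. For almost all $n$, some $\phi_n\in E$ of rank $c$ kills $P_n$. Use a product polarization, and let $\psi_n$ be the Rosati-symmetric idempotent of $E\otimes\R$ generating the same left ideal as $\phi_n[H_1^{1/2},\dots,H_m^{1/2}]$. It has rank $c$ and kills $[H_1^{-1/2},\dots,H_m^{-1/2}]P_n$, a vector of bounded norm.

The symmetric idempotents of rank $c$ form a compact set. So $\psi=\lim\psi_n$ exists, has rank $c$ and is null. Apply Lemma \ref{null}.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We return to the notation of the introduction, so that $d=\dim X$. Suppose that $X^{\{c\}}$ is Zariski dense. Take $x$ as in Lemma \ref{seq} and put $(A,P)=(\cA_{\pi(x)},x)$. This is a generating pair over the algebraic closure $K\subseteq\Omega$ of $\Qbar(x)$, and $\trdeg K=d$.

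As $H$ varies, the fields $K\cap F(H)$ are algebraically closed and totally ordered by inclusion. They therefore form a finite chain
$$
K\cap F(1)=K_0\subsetneq K_1\subsetneq\dots\subsetneq K_m=K .
$$
For $j\ge1$, all elements of $K_j\setminus K_{j-1}$ have comparable heights. Let $H_j$ be a sequence of powers of $4$ comparable with them, and put $H_0=1$. Then
$$
H_{j-1}=o(H_j),\qquad K\cap F(H_j)=K_j,\qquad K\cap F^-(H_j)=K_{j-1}.
$$

After an isogeny, $A=A_0\times\dots\times A_m$, where $(A_0\times\dots\times A_j,P)$ is the largest quotient pair defined over $K_j$. For $j\ge1$, the pair $(A_j,P)$ has no non-zero quotient defined over $K_{j-1}$, hence none defined over $F^-(H_j)$. Also $\delta(A_j,P/F^-(H_j))\le\trdeg(K_j/K_{j-1})$. So the non-zero ones among these pairs are as in Section \ref{voj}. Write $A_j=C_j\times V_j$ as there, and
$$
A=A^\flat\times C,\qquad A^\flat=A_0\times V_1\times\dots\times V_m,\qquad C=C_1\times\dots\times C_m .
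$$

The simple factors of $A_0$ are defined over $K_0$. Those of $V_j$ are defined over $K_j$ and not over $K_{j-1}$. Hence $c(A^\flat,P)=c(A_0,P)+\sum c(V_j,P)$. Adding the inequalities of Propositions \ref{bounded} and \ref{unbounded}, we obtain
\begin{equation}\label{key}
c(A^\flat,P)+c(C,P)\le d,\quad\text{with strict inequality if }A\ne A_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
If $A=A_0$, then \eqref{key} gives $c\le d$. Otherwise we apply \eqref{quot} to both $A^\flat$ and $C$ and get
$$
2c-g=\dim A^\flat+\dim C-2(g-c)\le c(A^\flat,P)+c(C,P)<d .
$$
Both conclusions contradict the hypotheses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balanced}]
Suppose the set in question is dense, and choose the sequence defining $x$ inside it. Let $B$ be a simple factor of $A$ defined over $K_j$. The fibers of those $\cB_i$ which are isogenous to $B$ have Faltings height at most $O(H_j)$. By hypothesis the corresponding $x_i$ have height $O(H_j)$. So the $B$-isotypic quotient of $(A,P)$ is defined over $K\cap F(H_j)=K_j$, and $B$ does not occur in $A_l$ for $l>j$.

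It follows that $C=0$. Then \eqref{key} gives $c(A,P)\le d$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $\Omega_\C$ be an ultrapower of $\C$. The definition of $c(\cdot,\cdot)$ and Lemma \ref{const} apply over $\Omega_\C$. We claim that every generating pair $(A,P)$ over $\Omega_\C$ satisfies
\begin{equation}\label{star}
2c(A,P)\le\dim A+\delta(A,P).
\end{equation}
If $\delta(A,P)=0$, then $c(A,P)=0$. Otherwise take a model $(Y,\cA',\sigma,y)$ over $\Qbar$ of dimension $\delta(A,P)$. Consider the closed subsets $\{\phi\sigma=0\}$ of $Y$ with $\rk\phi=c(A,P)$. They are defined over $\Qbar$. Their union contains almost all $y_n$, so it is dense. Theorem \ref{main}, applied to $\sigma(Y)$, gives \eqref{star}.

Suppose now that the theorem fails. Then there are generating subvarieties $X_n$ of bounded degree and fixed dimension $d$, and an integer $c>(g+d)/2$, such that every hypersurface of degree at most $n$ containing $X_n^{\{c\}}$ contains $X_n$. They define an irreducible variety $X$ over $\Omega_\C$. It is generating, since a relation over a finite cover of $X$ would pass to almost all $X_n$. The ultraproduct $\Xi$ of the sets $X_n^{\{c\}}(\C)$ is Zariski dense in $X$.

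Let $k\subseteq\Omega_\C$ be an algebraically closed field of finite transcendence degree over which $S$, $\cA$ and $X$ are defined. Let $(A_*,P_*)$ be the largest quotient of the generic pair of $X$ defined over $k$, and put $g_*=\dim A_*$. For almost all $n$ it is represented by a quotient of the generic pair of $X_n$, which is generating. Hence $c(A_*,P_*)=0$.

Since $k$ is countable, a diagonal argument gives, for every $r$, a point of $\Xi^r$ which is generic in $X^r$ over $k$. Its coordinates give pairs isogenous to $(A_*,P_*)\times(A_i',P_i')$, where $(A_i',P_i')$ has no non-zero quotient defined over $k$. The product of the $(A_i',P_i')$ is generating by Lemma \ref{gen}. Lemma \ref{const} and \eqref{star} give
$$
2(rc-g_*)\le r(g-g_*)+rd+\trdeg k .
$$
Letting $r\to\infty$, we find
\begin{equation}\label{half}
2c\le g-g_*+d,
\end{equation}
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{refined}]
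Suppose that $X^{\{c\}}$ is dense. The derivation of \eqref{half}, with $X_n=X$ and $k=\Qbar$, gives $2c\le g-g_0+d$. It remains to prove $c\le d+\mu$.

We use the decomposition from the beginning of this section. If $m=0$, then $c\le d$ by Proposition \ref{bounded}. Otherwise put $d'=\trdeg(K_m/K_{m-1})\ge1$. As $\delta(A/A_m,P)\le d-d'$, the definition of $\mu$ gives
\begin{equation}\label{mu}
g-g_0-\dim A_m\le\mu+d-d'.
\end{equation}

Fix $r$ and pass to the $r$-fold product ultrafilter. Thus a property of $(n_1,\dots,n_r)$ holds almost always if it holds for almost all $n_1$, then for almost all $n_2$, and so on. We get $r$ copies of all our objects, which we mark by superscripts. The fields $K^{(i)}$ are algebraically independent, and $H_m^{(i)}=o(H_m^{(i+1)})$.

A simple factor common to two copies of $A_m$ is defined over $\Qbar$, so it occurs in no $V_m^{(i)}$. Hence $\prod_iC_m^{(i)}$ and the $V_m^{(i)}$ have pairwise no common factor. Additivity and Proposition \ref{unbounded} give
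$$
c\Bigl(\prod_iA_m^{(i)},(P^{(i)})\Bigr)\le rd'.
$$
This is also true, trivially, if $A_m=0$.

Now write $A=A_*\times A'$ up to isogeny, where $(A_*,P)$ is the largest quotient defined over $\Qbar$ and $A_m$ is a factor of $A'$. We have $c(A_*,P)=0$ and $\dim A_*=g_0$. Apply Lemma \ref{const} to the copies of $A'$, and then \eqref{quot}. We get
$$
r\dim A_m-rd'\le r(g-g_0)-(rc-g_0).
$$
Letting $r\to\infty$ gives $c\le d'+g-g_0-\dim A_m$, which is at most $d+\mu$ by \eqref{mu}.
\end{proof}

\begin{remark}\label{gap}
The conjectured range would follow if \eqref{key} held with $c(A,P)$ on the left. What is missing is control of the relations linking $A^\flat$ to $C$. A typical one says that a large multiple of a section meets a family of curves in a non-isotrivial abelian scheme. The space $Y$ of Section \ref{voj} would then be a fibration rather than a product, and we do not have the estimate \eqref{radii} in the direction of its base.
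\end{remark}

\section{Some consequences and an example}

Theorem \ref{uniform} and B\'ezout's theorem give a uniform form of the theorem of Barroero and Capuano in large codimension.

\begin{corollary}
Let $\cA\to S$ be as in Theorem \ref{uniform}. The number of points of a generating curve which lie in flat subgroup schemes of codimension at least $g/2+1$ is bounded in terms of the embedded scheme $\cA$ and the degree of the curve.
\end{corollary}

Applying Theorem \ref{main} to the image of a section of a fibered power, we obtain a specialization theorem with no hypothesis on the variation of the family.

\begin{corollary}\label{rank}
Let $\cB\to S$ be an abelian scheme over $\Qbar$ of relative dimension $b$. Suppose that its geometric generic fiber is simple and that its endomorphism ring $R$ is defined over $S$. Let $P_1,\dots,P_n$ be $R$-independent sections, with $nb>\dim S\ge1$. Then, for all $s\in S(\Qbar)$ outside a proper closed subset, the points $P_1(s),\dots,P_n(s)$ generate an $R$-module of rank greater than $(nb-\dim S)/(2b)$.
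\end{corollary}

For an example, take $r\ge1$ and $k\ge3$, and consider the $rk$ points of $E_\lambda$ with abscissas
$$
u_i+j\qquad(1\le i\le r,\ 1\le j\le k),
$$
where $\lambda,u_1,\dots,u_r$ are independent variables. None is torsion, since its abscissa is transcendental over $\Qbar(\lambda)$. The divisor $\lambda=u_i+j$ ramifies in the field of definition of exactly one of them. So the Galois group changes their signs independently, and they are linearly independent.

By Corollary \ref{rank}, for all algebraic $(\lambda,u_1,\dots,u_r)$ outside a hypersurface, the specialized points generate a group of rank greater than $(rk-r-1)/2$. On the other hand, the corresponding subvariety is covered by the curves on which only $u_1$ varies, and these lie in cosets of dimension $k$. It is therefore $t$-degenerate for every $t\ge k$, and the theorem of \cite{BCGT}, applied to it, excludes only ranks less than $k-1$.

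\begin{thebibliography}{BCGT}

\bibitem[BC]{BC} F. Barroero and L. Capuano, \emph{Unlikely intersections in families of abelian varieties and the polynomial Pell equation}, Proc. Lond. Math. Soc. 120 (2020), 192--219; arXiv:1801.02885.

\bibitem[BCGT]{BCGT} F. Barroero, L. Capuano, T. Ge and F. Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021), 237--298.

\bibitem[Ev]{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.

\bibitem[Fa]{Fal} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

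\bibitem[Ga]{Gao} Z. Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020), 2263--2297.

\bibitem[GH]{GH} Z. Gao and P. Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.

\bibitem[Ge]{Ge} T. Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

\bibitem[Ha]{Hab} P. Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. 176 (2009), 405--447.

\bibitem[HP]{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

\bibitem[La]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MZ]{MZ} D. Masser and U. Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. 132 (2010), 1677--1691.

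\bibitem[OAI]{OAI} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Pi]{Pink} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem[R\'e]{Rem} G. R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005), 459--495.

\bibitem[Si]{Sil} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983), 197--211.

\bibitem[St]{Stoll} M. Stoll, \emph{Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019), 923--956.

\bibitem[Vo]{Vojta} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991), 509--548.

\bibitem[ZP]{ZPs} \emph{On the Zilber--Pink conjecture for complex semiabelian varieties}, arXiv:2612.22379.

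\end{thebibliography}

\end{document}
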